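\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\bn}{\mathbf n}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Three-Dimensional Transonic Flow]
{Breakdown of Compensated Compactness for Three-Dimensional Transonic Flow}
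\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $h$-principle is proved for three-dimensional steady irrotational
compressible flow with adiabatic constant $\gamma\ge1$. Every smooth
gradient field close to a constant supersonic state is shown to be a weak
limit of continuous exact solutions that conserve momentum and have no
entropy dissipation. It follows that the compensated compactness framework
of Morawetz holds in three dimensions if and only if supersonic speeds are
excluded. The solutions are obtained by convex integration with Mach
waves, in which moments up to the fourth order are controlled. The method
is then applied to construct continuous transonic flows past all
sufficiently small indentations of a shock-free obstacle inside its
supersonic region, and global entropy solutions for supersonic flow past
three-dimensional Lipschitz perturbations of a wedge.
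\end{abstract}
\maketitle

\section{Introduction}

Two theorems of Morawetz have shaped the theory of steady planar transonic
flow. The first \cite{Mor56} says that a shock-free flow past a profile
does not survive a perturbation of the profile inside the supersonic
region, so that one has to look for weak solutions. The second
\cite{Mor85,Mor95} indicates how to find them. If approximate solutions
stay away from stagnation and cavitation, have bounded flow angles, and
have entropy dissipation measures compact in $H^{-1}_{loc}$, then a
subsequence converges almost everywhere (see \cite{Chen} for both theorems,
and also DiPerna \cite{DiPerna}). Chen-Slemrod-Wang \cite{CSW} introduced a
viscous problem that keeps the approximate solutions away from cavitation
when $1\le\gamma<3$. Chen-Giron-Schulz \cite{CGS} carried the program
through for supersonic flow with $\gamma=3$. In three dimensions,
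compactness has been known only for flows that are nowhere supersonic
(Huang-Wang-Wang \cite{HWW}; see \cite{CDSW} for the planar case).

This paper settles the remaining case: in three dimensions the compactness
theorem is false near every supersonic state, for every $\gamma\ge1$. We
prove that an \emph{arbitrary} smooth gradient field close to a constant
supersonic state is the weak limit of continuous exact solutions, of
uniformly small oscillation, for which \emph{all} entropy dissipation
measures vanish identically (Theorem \ref{hp}). Thus the sonic speed is the
exact limit of validity of the framework (Theorem \ref{sharp}). No choice of
artificial viscosity, invariant region, or entropy can extend the framework
itself past this speed.

The same construction gives two existence theorems. If a shock-free
obstacle is slightly indented inside its supersonic region, then, whatever
the shape of the indentation, there is still a flow whose velocity is
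continuous up to the obstacle (Theorem \ref{dent}). Hence the first theorem
of Morawetz does not extend to continuous three-dimensional flows either.
Moreover, uniform supersonic flow past a wedge has global entropy solutions
when the face of the wedge is perturbed by any function of two variables
with small Lipschitz constant (Theorem \ref{wedge}).

Our method is convex integration in the manner of Nash \cite{Nash} and De
Lellis-Sz\'ekelyhidi \cite{DS09,DS13}, set in the framework of Tartar
\cite{Tartar}. Treating the fluxes of additional conservation laws as
unknowns is an idea found in \cite{DDKT,Mark}, and the use of a piecewise
constant subsolution behind a shock comes from Chiodaroli-De Lellis-Kreml
\cite{CDK}. The constructions for compressible flow in \cite{CDK,GK,Mark}
rest on oscillations that carry vorticity, which are not available here.
Closer to our problem are the continuous solutions of Chen-Vasseur-Yu
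\cite{CVY} for a class of one-dimensional systems and the $C^1$ solutions of
Mao-Qu \cite{MQ} for elastodynamics under a null condition; no entropy
identity is imposed in either. See also Krupa \cite{Krupa} for
one-dimensional entropy solutions with a specially chosen pressure law. In
potential flow the only waves are the genuinely nonlinear Mach waves, whose
self-interaction is the source of compactness in the plane. The main new
observation is that, in space, this self-interaction can be absorbed by
finer Mach waves running in other directions (Lemma \ref{transversal}).

The results have the following limits. We do not show that a particular
viscous approximation diverges, only that its convergence cannot be deduced
from the framework. We do not solve the existence problem for a general
three-dimensional obstacle. No H\"older continuity is proved for our
solutions, and we do not claim that they are physically selected.

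The rest of the paper consists of nine sections. Section 2 contains the
equations. In Section 3, we find all entropy fluxes and state the
compactness framework. In Section 4, the equations are written as a
differential inclusion, and in Section 5 we introduce coordinates that
measure the distance from exact states. Section 6 gives one stage of the
iteration, and Section 7 its convergence. The breakdown of compactness is
proved in Section 8. Sections 9 and 10 treat the indented obstacle and the
wedge.

\section{Equations of Steady Potential Flow}

The velocity field $u:\Omega\to\R^3$, $\Omega\subset\R^3$, satisfies
\begin{equation}\label{pf}
\curl u=0,\qquad \Div(\rho u)=0
\end{equation}
in the sense of distributions. The pressure is $p=\rho^\gamma/\gamma$. For
$\gamma>1$, the density and the sound speed are determined from $q=|u|$ by
Bernoulli's law
$$
c^2=\rho^{\gamma-1}=1-\frac{\gamma-1}2q^2 .
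$$
For $\gamma=1$, we have $\rho=e^{-q^2/2}$ and $c=1$. In both cases
$\rho'(q)=-\rho q/c^2$ and $p'(q)=-\rho q$. Set
$q_{cr}=\sqrt{2/(\gamma+1)}$ and $q_{cav}=\sqrt{2/(\gamma-1)}\le\infty$. A
state is called supersonic if $q_{cr}<q<q_{cav}$.

With $L(u)=-p$, define
$$
m=DL=\rho u,\qquad g=D^2L=\rho\Big(I-\frac{u\otimes u}{c^2}\Big),\qquad
T=u\otimes m-LI=\rho u\otimes u+pI .
$$
These are the mass flux, the acoustic form, and the momentum flux. One more
differentiation gives
\begin{equation}\label{cubic}
D^3L(\xi,\xi,\xi)=-\frac{(\gamma+1)\rho}{c^4}(u\cdot\xi)^3
-\frac{3}{c^2}(u\cdot\xi)\,g(\xi,\xi).
\end{equation}
A vector $\xi\ne0$ is \emph{null} if $g(\xi,\xi)=0$, that is,
$|u\cdot\xi|=c|\xi|$. The null vectors are the normals of Mach waves. By
\eqref{cubic}, these waves are genuinely nonlinear:
\begin{equation}\label{gnl}
D^3L(\xi,\xi,\xi)\ne0\qquad\text{for every null }\xi .
\end{equation}

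Let $\cH$ be the set of supersonic states that do not point in the
direction $-e_1$. It is contractible, so there is a smooth orthonormal frame
$(u/q,n_1,n_2)$ on $\cH$. For $y=(y_0,y_1,y_2)$, put
$$
E(u)y=\rho^{-1/2}\Big(\frac{c\,y_0}{\sqrt{q^2-c^2}}\,\frac uq
+y_1n_1+y_2n_2\Big).
$$
Then $u\cdot Ey$ is a positive multiple of $y_0$, and
$$
g(Ey,Ey)=G(y):=y_1^2+y_2^2-y_0^2 .
$$

\section{Entropy Fluxes and the Compactness Framework}

A smooth vector function $Q(u)$ is an \emph{entropy flux} if $\Div Q(u)=0$
is an algebraic consequence of \eqref{pf} for smooth $u$. This means that
the symmetric part of $DQ$ equals $\alpha(u)g$ for some scalar $\alpha$. In
the plane there is an infinite-dimensional family of such fluxes. In space
only the physical ones remain, as Elling \cite{Elling} showed for unsteady
flow. For a symmetric matrix field $S$, write
$(\inc S)_{ij}=\epsilon_{ikl}\epsilon_{jmn}\partial_k\partial_mS_{ln}$.

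\begin{lemma}\label{entropies}
On the supersonic states, the entropy fluxes are exactly the functions
$$
Q(u)=X_0+X_1\times u+\alpha_0m(u)+T(u)X,
\qquad X_0,X_1,X\in\R^3,\quad\alpha_0\in\R .
$$
\end{lemma}

\begin{proof}
The operator $\inc$, taken in the variable $u$, annihilates symmetric
gradients. Since $g$ is a Hessian, we obtain
$$
0=\inc(\alpha g)_{ij}
=\epsilon_{ikl}\epsilon_{jmn}(\partial_k\partial_m\alpha)g_{ln}.
$$
The right side is the derivative of the cofactor map at $g$ in the
direction $A=D^2\alpha$, namely
$(\det g)\big(\tr(g^{-1}A)g^{-1}-g^{-1}Ag^{-1}\big)$. Hence
$A=\tr(g^{-1}A)g$, and a trace gives $A=0$. Thus
$\alpha=\alpha_0+X\cdot u$. The flux $\alpha_0m+TX$ has symmetric gradient
$\alpha g$, and a field with zero symmetric gradient has the form
$X_0+X_1\times u$.
\end{proof}

In particular, a supersonic solution of \eqref{pf} has no entropy
dissipation at all if it conserves momentum:
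\begin{equation}\label{mom}
\Div T(u)=0 .
\end{equation}
It is then also a solution of the steady full Euler equations with constant
specific entropy and constant Bernoulli function.

The sign of the dissipation at a shock is as follows.

\begin{lemma}\label{shock}
Let $u_-=u_++t_0\bn$ with $|\bn|=1$ and $t_0>0$, and suppose that
$m(u_-)\cdot\bn=m(u_+)\cdot\bn>0$. Then $\rho_+>\rho_-$,
$u_+\cdot\bn<c_+$, $u_-\cdot\bn>c_-$, and $(T(u_+)-T(u_-))\bn$ is a
positive multiple of $\bn$.
\end{lemma}

\begin{proof}
Along $u=u_++t\bn$, both $q$ and $u\cdot\bn/c$ increase. The function
$\psi(t)=m(u)\cdot\bn$ has $\psi'=\rho(1-(u\cdot\bn)^2/c^2)$ and
$\psi(0)=\psi(t_0)$. It therefore first increases and then decreases.
Finally, $(T(u_+)-T(u_-))\bn=\bn\int_0^{t_0}(\psi(t)-\psi(0))\,dt$.
\end{proof}

Since $u_-\cdot\bn>c_-$, we have $X\cdot\bn>0$ for all $X$ in the Mach cone
$$
\mathcal M(u_-)=\Big\{X\ne0:\ X\cdot u_-\ge|X|\sqrt{q_-^2-c_-^2}\Big\}.
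$$
A compressive shock thus satisfies the entropy inequalities
\begin{equation}\label{ineq}
\Div(T(u)X)\ge0\qquad\text{for all }X\in\mathcal M(u_-).
\end{equation}

In three dimensions, the framework of \cite{Mor85,Mor95} and
\cite[Section 6]{CSW} consists of two conditions on a sequence $u^\e$:

\smallskip
(A.1) $|u^\e|\le q^*$ a.e.\ in $\Omega$, for a constant $q^*<q_{cav}$;

\smallskip
(A.2) $\Div Q(u^\e)$ is precompact in $H^{-1}_{loc}(\Omega)$ for every
entropy flux $Q$.

\smallskip\noindent
The question is whether they imply precompactness in $L^1_{loc}(\Omega)$.

\section{Formulation as a Differential Inclusion}

Let $\cZ$ be the $12$-dimensional space of states $Z=(u,J,S)$, where
$u,J\in\R^3$ and $S$ is a symmetric matrix. We call $u$ the velocity of $Z$,
and we set
$$
K(u)=(u,m(u),T(u)).
$$
Equations \eqref{pf} and \eqref{mom} say that $Z=K(u)$ solves the linear
system
\begin{equation}\label{lin}
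\curl u=0,\qquad\Div J=0,\qquad\Div S=0 .
\end{equation}
The amplitudes of plane waves of \eqref{lin} with normal $k\ne0$ form the
six-dimensional space
$$
\Lambda_k=\{(u,J,S):\ u\times k=0,\ J\cdot k=0,\ Sk=0\}.
$$
These waves can be localized in the usual way.

\begin{lemma}\label{local}
Let $Y\in C_c^\infty(\R^3;\Lambda_k)$ and
$\theta=\lambda k\cdot x+\theta_0$. There are smooth solutions $Y^\lambda$
of \eqref{lin}, supported in $\supp Y$, with
$Y^\lambda=Y\cos\theta+O(\lambda^{-1})$ as $\lambda\to\infty$. The velocity
of $Y^\lambda$ is the gradient of a function of size $O(\lambda^{-1})$
supported in $\supp Y$.
\end{lemma}

\begin{proof}
For $Y=(w,J,S)$ and $|k|=1$, take
\[
Y^\lambda=\big(\lambda^{-1}\nabla(w\cdot k\sin\theta),\
\lambda^{-2}\curl\curl(J\cos\theta),\
\lambda^{-4}\inc\inc(S\cos\theta)\big).\qedhere
\]
\end{proof}

Fix a supersonic state $u$. For $Y=(w,J,S)$, put
$\Phi_kY=(J\cdot k,\ Sk-(J\cdot k)u)$. Then $Y\in\Lambda_k$ if and only if
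$w\times k=0$ and $\Phi_kY=0$. The velocity of $DK\,k$ is $k$, and that of
$D^2K(\xi,\xi')$ is zero. Differentiating $T=u\otimes m-LI$, we find
\begin{equation}\label{flux}
\begin{split}
\Phi_k(DK\,k)&=\big(g(k,k),\ 0\big),\\
\Phi_k(D^2K(\xi,\xi'))&=\big(D^3L(\xi,\xi',k),\
g(\xi',k)\xi+g(\xi,k)\xi'-g(\xi,\xi')k\big).
\end{split}
\end{equation}

\begin{lemma}\label{transversal}
Let $\mathcal T_u\subset\cZ$ be spanned by the range of $DK(u)$ and the
vectors $D^2K(u)(\xi,\xi)$ with $\xi$ null. Then
$\mathcal T_u+\Lambda_k=\cZ$ for every $k\ne0$.
\end{lemma}

\begin{proof}
Modulo the range of $DK$, every element of $\cZ$ has zero velocity. It is
therefore enough to show that the images under $\Phi_k$ of $DK\,k$ and of
the vectors $D^2K(\xi,\xi)$ span $\R^4$. Suppose that $(\alpha,X)$ is
orthogonal to all of them. By \eqref{flux},
$$
\alpha\,g(k,k)=0,\qquad
\alpha D^3L(\xi,\xi,k)+2g(\xi,k)\,X\cdot\xi=0\quad\text{for all null }\xi .
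$$
If $k$ is not null, then $\alpha=0$. If $k$ is null, the choice $\xi=k$ and
\eqref{gnl} again give $\alpha=0$. Hence $g(\xi,k)\,X\cdot\xi=0$ on the null
cone. This cone is not contained in the union of two planes, so $X=0$.
\end{proof}

\begin{remark}
In two dimensions the null cone is a pair of lines, and the lemma fails for
null $k$. This is where the planar and spatial problems differ.
\end{remark}

\section{Moment Coordinates via the Div-Curl Identities}

Let $\cF$ be the $17$-dimensional space of functions on $\cZ$ spanned by the
affine functions, $J\cdot u$, and the components of $Su$. The quadratic part
of every $F\in\cF$ vanishes on every $\Lambda_k$. For $v\in\cH$, write
$$
F[v](y)=F\big(K(v+E(v)y)\big).
$$
We say that $F$ has the \emph{leading term} $P$ at $v$ if $P$ is a
homogeneous polynomial of degree $d$ and $F[v]=P+O(|y|^{d+1})$.

Fix the five $G$-null vectors
$$
\ell_i=\Big(1,\cos\frac{2\pi i}5,\sin\frac{2\pi i}5\Big),\qquad
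C_*:=\frac15\sum_{i=1}^5\ell_i\otimes\ell_i
=\diag\Big(1,\frac12,\frac12\Big).
$$
A quadratic form vanishing at all $\ell_i$ is a multiple of $G$. We may thus
fix quadratic forms $P_i$ with $P_i(\ell_j)=\delta_{ij}$; together with $G$
they form a basis of the quadratic forms. Let $H(y)=y_0^2\,y\in\R^3$.

\begin{proposition}\label{basis}
There is a basis $\{F_P^v\}$ of $\cF$, depending smoothly on $v\in\cH$,
whose leading terms $P$ at $v$ are the components of
$$
1,\qquad y,\quad G,\quad Gy,\qquad P_1,\dots,P_5,\quad H,\quad
R=r_0y_0^4+r_1y_0^2G+r_2G^2 .
$$
Here $r_0,r_1,r_2$ depend on $v$, and $r_1\ne0$. Moreover, $F^v_1=1$, and
the seven functions $F_y^v,F_G^v,F_{Gy}^v$ vanish on all states with
velocity $v$.
\end{proposition}

\begin{proof}
There are three steps. Write $w=u-v$ and
$\tilde L=L(u)-L(v)-m(v)\cdot w$.

\medskip\noindent\emph{Step 1: Degrees up to three.}
The functions
$$
w,\qquad (J-m(v))\cdot w,\qquad (S-T(v))w-\big((J-m(v))\cdot w\big)v
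$$
belong to $\cF$ and vanish when $u=v$. At $Z=K(u)$ they equal $w$,
$w\cdot D\tilde L$, and $(w\cdot D\tilde L-\tilde L)w$. Their leading terms
are $Ey$, $G$, and $\frac12G\,Ey$, which gives $F_y^v,F^v_G,F^v_{Gy}$.

Since $3L=m\cdot u-\tr T$, both $L$ and the entries of $u\otimes m$ have the
form $F\circ K$. The same is then true of $\tilde L$ and of
$Ay\cdot\nabla_y\tilde L$ for every matrix $A$. By \eqref{cubic},
$$
\tilde L=\tfrac12G+k_0y_0^3+k_1y_0G+O(|y|^4),\qquad k_0\ne0 .
$$
The functions $Ay\cdot\nabla_y\tilde L$ realize every quadratic leading
term. The functions
$$
y\cdot\nabla_y\tilde L-2\tilde L,\qquad
(y_1\partial_0+y_0\partial_1)\tilde L,\qquad
(y_2\partial_0+y_0\partial_2)\tilde L
$$
have cubic leading terms, equal to $k_0y_0^3$, $3k_0y_0^2y_1$, and
$3k_0y_0^2y_2$ modulo multiples of $G$. This gives $F_{P_i}^v$ and $F_H^v$.
We now have sixteen functions with independent leading terms of degree at
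most three. The space
$\mathcal N_v=\{F\in\cF: F[v]=O(|y|^4)\}$ therefore has dimension at most
one.

\medskip\noindent\emph{Step 2: Existence of the quartic element.}
By rotation we may take $v=q_0e_1$. The seven functions
$$
1,\quad u_1,\quad J_1,\quad S_{11},\quad S_{22}+S_{33},\quad J\cdot u,\quad
(Su)_1
$$
are invariant under rotations about $e_1$. The invariant polynomials in $y$
of degree at most three form a space of dimension six. Hence
$\mathcal N_v$ is a line spanned by a combination $F\ne0$ of these seven
functions, and the quartic term of $F[v]$ has the stated form. The lines
$\mathcal N_v$ are the kernels of a smooth family of linear maps of constant
rank. Since $\cH$ is contractible, they have a smooth generator $F_R^v$.

\medskip\noindent\emph{Step 3: Proof that $r_1\ne0$.}
Put $\Pi=\rho q^2+p$, $X=q^2/c^2$, and $p_0=p(q_0)$. We have
\begin{equation}\label{Pi}
\frac{d\Pi}{d\rho}=q^2-c^2,\qquad \frac{d\Pi}{dp}=X-1,\qquad
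X'(q)=\frac{2q}{c^4}.
\end{equation}
In particular $d^2\Pi/d\rho^2\ne0$ and $d^2\Pi/dp^2\ne0$. The function
$f=F\circ K$ has the form
$$
f=A(q)+B(q)u_1+\tfrac\delta2\rho(u_2^2+u_3^2),\qquad
A\in\operatorname{span}\{1,p,\Pi\},\quad
B\in\operatorname{span}\{1,\rho,\Pi\},
$$
with $(A,B,\delta)\ne0$. Suppose that $r_1=0$. Then
$$
u_2(\delta\rho u_1-B)=(u_1\partial_{u_2}-u_2\partial_{u_1})f
=\text{const}\cdot u_2\,g(w,w)+O(|w|^4).
$$
Also
$\Pi-p_0-q_0\rho u_1=w\cdot D\tilde L-\tilde L=\frac12g(w,w)+O(|w|^3)$.
Thus, for some constant $b$,
$$
(\delta-bq_0)\rho u_1-B+b(\Pi-p_0)=O(|w|^3).
$$
Restriction to the sphere $q=q_0$ gives $\delta=bq_0$. Then
$B=b(\Pi-p_0)$, because $d^2\Pi/d\rho^2\ne0$. On the axis $u=qe_1$ we obtain
\begin{equation}\label{axis}
A+b\,q(\Pi-p_0)=O(|q-q_0|^4).
\end{equation}
Apply $\frac{d}{dq}\frac d{dX}\frac d{dp}$ at $q_0$. By \eqref{Pi}, this
operator annihilates $A$. With $j=\rho q$, so that $p'=-j$ and
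$j'/j=(1-X)/q$, we compute
\begin{align*}
\frac d{dp}\big(q(\Pi-p_0)\big)&=q(X-2)-\frac{p-p_0}j,\\
\frac d{dX}\frac d{dp}\big(q(\Pi-p_0)\big)
&=q+\frac{X-1+(p-p_0)j'/j^2}{X'} .
\end{align*}
Since $qX''/X'=1+2(\gamma-1)X$, the derivative of the last expression at
$q_0$ is
$$
2+\frac{X-1}{qX'}\Big(1-\frac{qX''}{X'}\Big)
=2-(\gamma-1)(q^2-c^2)=(\gamma+1)c^2\ne0 .
$$
Hence $b=0$, $\delta=0$, and $B=0$. Then \eqref{axis} and
$d^2\Pi/dp^2\neq0$ give $A=0$, a contradiction.
\end{proof}

We use the same letter for a homogeneous polynomial and its symmetric
multilinear form, and we allow a symmetric matrix to fill two slots. For a
state $Z$ with velocity $u\in\cH$, define
\begin{equation}\label{coord}
\begin{gathered}
C_i=F^u_{P_i}(Z),\qquad \tau=F_H^u(Z)\in\R^3,\qquad \sigma=F_R^u(Z),\\
C=\sum_{i=1}^5C_i\,\ell_i\otimes\ell_i,\qquad \kappa=\sigma-3R(C,C),\qquad
\Theta(Z)=(\tau,\kappa).
\end{gathered}
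\end{equation}
For a weak limit $Z$ of solutions with small oscillation, $C$, $\tau$, and
$\sigma$ are, to leading order, central moments of the Young measure of
orders two, three, and four, and $\kappa$ is a fourth cumulant.

On the states with a given velocity $u$, the nine functions
$C_i,\tau,\sigma$ are affine and vanish at $K(u)$. By Proposition
\ref{basis}, they span all such functions. Therefore
\begin{equation}\label{Gamma}
(C,\tau,\sigma)=\Gamma(u)\big(Z-K(u)\big),
\end{equation}
where $\Gamma(u)$ is a linear isomorphism between nine-dimensional spaces,
smooth in $u$. In particular $(u,C_i,\tau,\kappa)$ are coordinates for $Z$.

\begin{lemma}\label{onto}
Let $u\in\cH$.
\begin{enumerate}
\item[(i)] If $G(\eta)=0$, then
$\frac12\Gamma(u)D^2K(E\eta,E\eta)=(\eta\otimes\eta,0,0)$.
\item[(ii)] For $k\ne0$, the map $D\Theta(K(u))$ has a right inverse
$\mathcal R_k(u):\R^4\to\Lambda_k$, smooth in $(u,k)$ and homogeneous of
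degree zero in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=E\eta$. By \eqref{flux}, $DK\,\xi\in\Lambda_\xi$, so
$D^2F(DK\,\xi,DK\,\xi)=0$ for $F\in\cF$. Hence
$\frac12DF\cdot D^2K(\xi,\xi)$ is the quadratic Taylor term of $F[u]$
evaluated at $\eta$. This proves (i). The map $D\Theta(K(u))$ is onto by
\eqref{Gamma}, and it vanishes on $\mathcal T_u$ by (i). By Lemma
\ref{transversal}, its restriction to $\Lambda_k$ is onto. Take the right
inverse of least norm.
\end{proof}

We also need the rule for moving the base point. Define
$\varpi(y)\in\R^3$, linear in $y$, by
$$
\varpi(y)\cdot\zeta=4r_0y_0\zeta_0+2r_1G(y,\zeta).
$$
Then $y\cdot\nabla R(\zeta)=\varpi(y)\cdot H(\zeta)$ modulo multiples of
$G(\zeta)$. Since $r_1\ne0$, we have $\varpi(\ell_i)\ne0$.

\begin{lemma}\label{shift}
Let $u$ range over a compact subset of $\cH$, and let $y,\hat C,\hat\tau$ be
bounded. Suppose that, as $a\to0$, the state $Z'$ has coordinates
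$$
u'=u+aE(u)y+O(a^2),\quad C'=a^2\hat C+O(a^3),\quad
\tau'=a^3\hat\tau+O(a^4),\quad\sigma'=O(a^3).
$$
Then
\begin{align*}
F_H^u(Z')&=a^3\big(\hat\tau+3H(y,\hat C)+H(y)\big)+O(a^4),\\
F_R^u(Z')&=(1+O(a))\sigma'
+a^4\big(\varpi(y)\cdot\hat\tau+6R(y,y,\hat C)+R(y)\big)+O(a^5).
\end{align*}
\end{lemma}

\begin{proof}
Let $F=F_P^u$ be one of these functions, with $d=\deg P$. Expand it in the
basis at $u'$: $F=\sum f_{P'}F^{u'}_{P'}$. By smoothness, the coefficient of
$F_R^{u'}$ is $1+O(a)$ if $P=R$, and $O(a)$ otherwise. Since
$$
F[u'](\zeta)=F[u]\big(ay+O(a^2)+(I+O(a))\zeta\big),
$$
its Taylor term of degree $r\le3$ is
$a^{d-r}P(y+\zeta)_r+O(a^{d-r+1})$, where the subscript denotes the part of
degree $r$ in $\zeta$. By induction on $r$, the same formula holds for
$\sum_{\deg P'=r}f_{P'}P'$, because the basis functions of lower degree have
coefficients $O(a^{d-r+1})$. Now evaluate the expansion at $Z'$. The
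functions $F_y^{u'},F_G^{u'},F_{Gy}^{u'}$ vanish there, and the others take
the values $1,C_i',\tau',\sigma'$.
\end{proof}

\section{Choice of the Oscillations}

For positive constants $\e_3,\e_4$, a state $Z$, and a number $a>0$, put
\begin{equation}\label{defect}
\Delta(Z,a)=\max\Big\{4\max_i\Big|\frac{C_i}{a^2}-1\Big|,\
\frac{|\tau|}{\e_3a^3},\ \frac{|\kappa|}{\e_4a^4}\Big\}.
\end{equation}
If $\Delta\le1$, then $Z-K(u)=O(a^2)$. One stage of the iteration halves
$a^2$ and keeps $\Delta$ under control. To obtain a continuous limit, this
must be achieved at every point, and not only on average. We use many waves
and the following consequence of Weyl's method \cite{Weyl}.

\begin{lemma}\label{weyl}
With $P$ ranging over the real polynomials of degree at most two,
$$
\delta_N:=\max_{r=1,2}\,\sup_P
\Big|\frac1N\sum_{l=1}^Ne^{\mathrm i r(l^3+P(l))}\Big|\to0
\qquad\text{as }N\to\infty .
$$
\end{lemma}

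\begin{proof}
Two applications of van der Corput's inequality, with shifts $h,h'\ge1$ in a
fixed range, reduce the claim to the boundedness of geometric sums with
ratio $e^{6\mathrm i rhh'}$. This ratio is independent of $P$, and it is not
$1$ because $\pi$ is irrational.
\end{proof}

\begin{proposition}\label{stage}
For each compact $\cK\subset\cH$ there are $\e_3,\e_4,a_*,M_1>0$ with the
following property. Let $D\subset\R^3$ be open and $D_0\subset D$ compact.
Let $Z\in C^\infty(D;\cZ)$ and $a\in C^\infty(D)$ satisfy
$$
u\in\cK,\qquad0<a\le a_*,\qquad\Delta(Z,a)\le1 .
$$
Then there are $s\in C_c^\infty(D;[0,1])$, equal to $1$ on $D_0$, and smooth
solutions $W^\lambda$ of \eqref{lin} supported in $\supp s$ such that, for
all large $\lambda$,
\begin{equation}\label{gain}
|W^\lambda|\le M_1a,\qquad
\Delta\Big(Z+W^\lambda,\,a\sqrt{1-\tfrac s2}\Big)
\le\frac{1-s}{(1-\frac s2)^2}\,\Delta(Z,a)+\frac14 .
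\end{equation}
As $\lambda\to\infty$, $W^\lambda\to0$ weakly-$*$ in $L^\infty$. Its velocity
is the gradient of a function supported in $\supp s$ that tends to zero
uniformly.
\end{proposition}

\begin{proof}
We shall fix, in this order, a large integer $N$, a small number $\e$, a
number $B>1$, and a small number $a_*\le1$. They depend only on $\gamma$ and
$\cK$. Set
\begin{equation}\label{eps}
\e_3=N^{-1/2},\qquad \e_4=\delta_N^{-1/2}N^{-1}.
\end{equation}
The letter $M_0$ denotes constants depending only on $\gamma$ and $\cK$. The
constants in $O(\cdot)$ may also depend on $N,\e,B$, but on nothing else. The
symbol $o(1)$ denotes a quantity bounded by $M_N\e+O(a)$, where $M_N$ depends
only on $\gamma,\cK,N$. There are six steps.

\medskip\noindent\emph{Step 1: Controls and cutoffs.}
Write $C=a^2\hat C$, $\tau=a^3\hat\tau$, and $\kappa=a^4\hat\kappa$. Define
smooth functions on $D$ by
$$
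\alpha_i=\hat C_i-\frac12\in\Big[\frac14,\frac34\Big],\qquad
b_i=\frac{\ell_i\cdot C_*^{-1}\hat\tau}{15\alpha_i},\qquad
\beta_i=\frac{\hat\kappa\,\varpi(\ell_i)}{5\alpha_i|\varpi(\ell_i)|^2}.
$$
Since $H(\ell_i)=\ell_i$,
\begin{equation}\label{controls}
3\sum_i\alpha_ib_iH(\ell_i)=\hat\tau,\quad
\sum_i\alpha_i\varpi(\ell_i)\cdot\beta_i=\hat\kappa,\quad
|b_i|\le M_0\e_3,\quad|\beta_i|\le M_0\e_4 .
\end{equation}

Take $\chi\in C_c^\infty((-1,1)^3)$ with
$\sum_{j\in\mathbb Z^3}\chi^2(x-j)=1$, and let $\chi_j(x)=\chi(x/h-j)$. Keep
only those $j$ for which $\supp\chi_j$ meets $D_0$, and put
$s=\sum_j\chi_j^2$. Choose $h$ so small that each cube $hj+[-h,h]^3$ lies in
$D$ and the oscillations of $u$, $a$, and $b_i$ on it are at most the minimum
of $a^2$ there. Number the classes of $j$ modulo $2$ by
$\iota(j)\in\{0,\dots,7\}$. Distinct cutoffs of the same class have disjoint
supports.

\medskip\noindent\emph{Step 2: Frequencies.}
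The waves are indexed by $n=(j,i,l)$ with $1\le i\le5$ and $1\le l\le N$. We
call $n$ \emph{active} at $x$ if $x\in\supp\chi_j$. At most $40N$ waves are
active at any point. Let $\eta_n$ be obtained from
$$
(1+z^2,\,1-z^2,\,2z),\qquad z=\e\,(l+N\iota(j)),
$$
by rotating the last two components through the angle $2\pi i/5$. Then
$G(\eta_n)=0$ and $\eta_n=\ell_i+o(1)$. For small $\e$ the active $\eta_n$
are pairwise non-parallel, so that
\begin{equation}\label{nonnull}
G(\eta_n,\eta_{n'})\ne0\qquad\text{for active }n\ne n'.
\end{equation}

Put $\omega_n=B^{5\iota(j)+i}$. We claim that $B$ can be chosen so that
\begin{equation}\label{nonres}
\sum_n\nu_n\omega_n\eta_n\ne0
\end{equation}
for every integer vector $\nu$ supported on active waves with
$0<|\nu|:=\sum|\nu_n|\le4$. For fixed $(j,i)$, the relation
$\sum_l\nu_n\eta_n=0$ means $\sum_l\nu_n(1,l,l^2)=0$. This forces these
$\nu_n$ to vanish, since at most two numbers are determined by their number,
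their sum, and the sum of their squares. The left side of \eqref{nonres} is
therefore one of finitely many nonzero polynomials in $B$, which proves the
claim.

Define the constant vectors
$$
\xi_n=E(v_{ji})\eta_n,\qquad
v_{ji}=\big(u+\tfrac12ab_iE(u)\ell_i\big)\big|_{x=hj},\qquad
k_\nu=\sum_n\nu_n\omega_n\xi_n .
$$
From now on $E$, $g$, and the derivatives of $L$ and $K$ are evaluated at
$u(x)$. Where $n$ is active, $\xi_n=E\eta_n+O(a)$. Thus $k_\nu\neq0$ for the
vectors $\nu$ in \eqref{nonres}, if $a_*$ is small. Since $\xi_n$ is null at
$v_{ji}$,
$$
g(\xi_n,\xi_n)+\tfrac12ab_iD^3L(\xi_n,\xi_n,E\ell_i)=O(a^2).
$$
By \eqref{gnl}, it follows that
\begin{equation}\label{bn}
b_n:=-\frac{2g(\xi_n,\xi_n)}{aD^3L(\xi_n,\xi_n,\xi_n)}=b_i+o(1).
\end{equation}
We also write $\beta_n=\beta_i$.

\medskip\noindent\emph{Step 3: The oscillation to second order.}
Until Step 6, the phases $\theta_n\in\R/2\pi\mathbb Z$ are independent
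variables, and $\av\cdot$ denotes the mean over them. Put
$$
A_n=\chi_j\sqrt{2\alpha_i/N},\qquad t_n=A_n\cos\theta_n,\qquad
y=\sum_nt_n\eta_n .
$$
By \eqref{flux} and \eqref{bn}, the vector
$$
DK\,\xi_n+\tfrac12ab_nD^2K(\xi_n,\xi_n)
$$
lies within $O(a^2)$ of $\Lambda_{\xi_n}$. Let $Y_n$ be its orthogonal
projection onto this space. For active $n\ne n'$ and
$k=\omega_n\xi_n\pm\omega_{n'}\xi_{n'}$, the number $g(k,k)$ is bounded away
from zero by \eqref{nonnull}. By \eqref{flux}, the vector
$$
D^2K(\xi_n,\xi_{n'})-\frac{D^3L(\xi_n,\xi_{n'},k)}{g(k,k)}\,DK\,k
$$
is mapped by $\Phi_k$ to
$\big(0,\ \omega_ng(\xi_n,\xi_n)\xi_{n'}
\pm\omega_{n'}g(\xi_{n'},\xi_{n'})\xi_n\big)=O(a)$.
Let $Y^\pm_{nn'}$ be its projection onto $\Lambda_k$. Order the waves in any
way, and set
$$
W_1=a\sum_nt_nY_n
+\frac{a^2}2\sum_{n<n'}\sum_\pm A_nA_{n'}\cos(\theta_n\pm\theta_{n'})
Y^\pm_{nn'} .
$$
The velocity of $W_1$ is $w=aEy+O(a^2)$, and
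$$
W_1=DK\,w+\frac{a^2}2\sum_nb_nt_nD^2K(\xi_n,\xi_n)
+a^2\sum_{n<n'}t_nt_{n'}D^2K(\xi_n,\xi_{n'})+O(a^3).
$$
The last sum cancels the mixed terms in the Taylor expansion of $K(u+w)$.
With $d_n=b_nt_n-t_n^2$, we obtain
$$
Z+W_1-K(u+w)=Z-K(u)+\frac{a^2}2\sum_nd_nD^2K(E\eta_n,E\eta_n)+O(a^3).
$$
By \eqref{Gamma} and Lemma \ref{onto}(i), the coordinates of $Z+W_1$ satisfy
\begin{equation}\label{second}
\begin{gathered}
u'=u+aEy+O(a^2),\qquad C'=a^2\hat C'+O(a^3),\qquad
(\tau',\kappa')=O(a^3),\\
\text{where}\quad\hat C'=\hat C+\sum_nd_n\,\eta_n\otimes\eta_n .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 4: Correctors of orders three and four.}
By a \emph{profile} we mean a sum
$\sum_{|\nu|\le4}f_\nu(x)\cos(\nu\cdot\theta)$, over $\nu$ modulo sign, in
which $f_\nu$ is smooth, $f_\nu=O(a^{|\nu|})$, and $f_\nu$ vanishes unless
all waves occurring in $\nu$ are active. At each point the number of nonzero
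terms is bounded in terms of $N$. If $W$ is a profile with mean zero, then
$\Theta(Z+W)$ is a profile up to $O(a^5)$. Indeed, expand $\Theta$ to fourth
order at $Z$, multiply out, and discard the modes with $|\nu|\ge5$.

Since $W_1$ is such a profile, \eqref{second} gives
$$
\Theta(Z+W_1)-\Big(a^3\sum_nt_n\beta_n,\,0\Big)
=\sum_{|\nu|\le4}f_\nu\cos(\nu\cdot\theta)+O(a^5),\qquad f_\nu=O(a^3).
$$
Add the profile
$W_2=-\sum_{\nu\ne0}\mathcal R_{k_\nu}(u)f_\nu\cos(\nu\cdot\theta)$. We have
$$
\Theta(Z+W_1+W_2)=\Theta(Z+W_1)+D\Theta(K(u))W_2+O(a^4).
$$
By Lemma \ref{onto}(ii), the new coefficients $f_\nu$ with $\nu\ne0$ are
$O(a^4)$. A second correction $W_3$ of the same form makes them $O(a^5)$. The
sum
$$
W=W_1+W_2+W_3=\sum_{0<|\nu|\le4}W_\nu\cos(\nu\cdot\theta)
$$
is a profile with $W_\nu\in\Lambda_{k_\nu}$. Since $W_2+W_3=O(a^3)$, the
coordinates of $Z'=Z+W$ still satisfy \eqref{second}. In addition,
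\begin{equation}\label{third}
\tau'=a^3\hat\tau'+O(a^5),\qquad\hat\tau'=\bar\tau+\sum_nt_n\beta_n,\qquad
\kappa'=a^4\bar\kappa+O(a^5),
\end{equation}
where $\bar\tau$ and $\bar\kappa$ do not depend on $\theta$. So far we know
only that $\bar\tau=O(1)$ and $\bar\kappa=O(a^{-1})$.

\medskip\noindent\emph{Step 5: The mean values.}
Distinct modes of $W$ are orthogonal, and the quadratic part of each
$F\in\cF$ vanishes at $W_\nu$. Hence
\begin{equation}\label{mean}
\av{F(Z')}=F(Z)\qquad\text{for all }F\in\cF .
\end{equation}
Take $F=F_H^u$ and use Lemma \ref{shift}. Since odd powers of $t_n$ have mean
zero,
\begin{equation}\label{taubar}
\hat\tau=\bar\tau+3\sum_nb_n\av{t_n^2}H(\eta_n)+O(a).
\end{equation}
Next take $F=F_R^u$. With $\sigma=\kappa+3R(C,C)$, Lemma \ref{shift} gives
\begin{align*}
\hat\kappa+3R(\hat C,\hat C)={}&(1+O(a))\bar\kappa
+\sum_n\av{t_n^2}\varpi(\eta_n)\cdot\beta_n\\
&+\big\langle3R(\hat C',\hat C')+6R(y,y,\hat C')+R(y)\big\rangle+O(a).
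\end{align*}
In particular $\bar\kappa=O(1)$. Insert the formula for $\hat C'$ and use
$\av{d_n}=-\av{t_n^2}$. The terms linear in $\hat C$ cancel. For an ordered
pair $n\ne n'$, the coefficient of $R(\eta_n,\eta_n,\eta_{n'},\eta_{n'})$ is
$(3-6+3)\av{t_n^2}\av{t_{n'}^2}=0$. All other mixed terms have mean zero by
independence. Finally,
$\av{3d_n^2+6t_n^2d_n+t_n^4}=3b_n^2\av{t_n^2}-2\av{t_n^4}$. Therefore
\begin{equation}\label{kappabar}
\hat\kappa=\bar\kappa+\sum_n\av{t_n^2}\varpi(\eta_n)\cdot\beta_n
+\sum_n\big(3b_n^2\av{t_n^2}-2\av{t_n^4}\big)R(\eta_n)+O(a).
\end{equation}
Now $\av{t_n^2}=\chi_j^2\alpha_i/N$ and $\av{t_n^4}=\frac32\av{t_n^2}^2$. By
\eqref{controls} and \eqref{bn}, identities \eqref{taubar} and
\eqref{kappabar} yield
\begin{equation}\label{means}
\bar\tau=(1-s)\hat\tau+o(1),\qquad
|\bar\kappa-(1-s)\hat\kappa|\le\frac{M_0}N+o(1).
\end{equation}

\medskip\noindent\emph{Step 6: Pointwise estimates.}
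Substitute $\theta_n=\lambda\omega_n\xi_n\cdot x+l^3$. For fixed $(j,i)$, the
first term is a polynomial of degree at most two in $l$. Lemma \ref{weyl}
gives, for all $x$ and $\lambda$,
$$
\Big|\sum_{l=1}^Nt_n\Big|\le2\sqrt N\delta_N,\qquad
\Big|\sum_{l=1}^Nt_n^2-\chi_j^2\alpha_i\Big|\le\delta_N .
$$
We combine this with \eqref{eps}, \eqref{controls}, \eqref{second},
\eqref{third}, and \eqref{means}. Since
$\hat C_i-s\alpha_i=1-\frac s2+(1-s)(\hat C_i-1)$, the result is
\begin{align*}
\big|a^{-2}C_i'-(1-\tfrac s2)-(1-s)(\hat C_i-1)\big|&\le M_0\delta_N+o(1),\\
\big|a^{-3}\tau'-(1-s)\hat\tau\big|&\le M_0\delta_N^{1/2}\e_3+o(1),\\
\big|a^{-4}\kappa'-(1-s)\hat\kappa\big|&\le M_0\delta_N^{1/2}\e_4+o(1).
\end{align*}
As $\frac12\le1-\frac s2\le1$, it follows that
$$
\Delta\Big(Z',a\sqrt{1-\tfrac s2}\Big)
\le\frac{1-s}{(1-\frac s2)^2}\Delta(Z,a)+M_0\delta_N^{1/2}+o(1).
$$
Choose $N$, then $\e$ and $B$, and then $a_*$, so that the last two terms add
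up to at most $\frac18$.

Finally, apply Lemma \ref{local} to each of the finitely many modes of $W$,
and let $W^\lambda$ be the sum. Then $W^\lambda-W\to0$ uniformly as
$\lambda\to\infty$. Since $W=O(a)$ and $a$ is bounded below on the compact set
$\supp s$, we obtain \eqref{gain} for large $\lambda$. The weak convergence
follows from $k_\nu\ne0$.
\end{proof}

\section{Convergence of the Iteration}

Fix a compact set $\cK_0\subset\cH$ and a compact neighborhood
$\cK\subset\cH$ of it. Take the constants of Proposition \ref{stage} for
$\cK$, and decrease $a_*$ so that $\cK$ contains the $5M_1a_*$-neighborhood
of $\cK_0$.

\begin{definition}
A pair $(Z,a)$ of smooth functions on an open set $D$ is \emph{admissible} if
$u\in\cK_0$, $0<a\le a_*$, and $\Delta(Z,a)\le\frac12$ in $D$.
\end{definition}

\begin{theorem}\label{main}
Let $(Z,a)$ be admissible on $D$, with velocity $u$. There are Lipschitz
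functions $\varphi_n$ on $\R^3$, vanishing outside $D$ and of class $C^1$ in
$D$, such that $u_n=u+\nabla\varphi_n$ has the following properties:
\begin{enumerate}
\item[(i)] $|K(u_n)-Z|\le5M_1a$ in $D$;
\item[(ii)] $K(u_n)-Z$, extended by zero, solves \eqref{lin} in $\R^3$;
\item[(iii)] $\varphi_n\to0$ uniformly, and $K(u_n)\to Z$ weakly-$*$ in
$L^\infty(D)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Start from $(Z_0,a_0)=(Z,a)$. Given $(Z_k,a_k)$, apply Proposition
\ref{stage} with a compact set $D_k$ to obtain
$$
Z_{k+1}=Z_k+W_k^{\lambda_k},\qquad a_{k+1}=a_k\sqrt{1-s_k/2}.
$$
Choose the sets so that $\supp s_k\subset D_{k+1}$ and their interiors exhaust
$D$.

We check that the hypotheses persist. Fix $x\in D$, and let $k_0$ be the first
index with $x\in\supp s_{k_0}$. Nothing changes at $x$ before stage $k_0$.
Since $1-s\le(1-\frac s2)^2$, we have $\Delta\le\frac34$ at $x$ after this
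stage. At every later stage $s_k(x)=1$, so $a_k^2$ is halved and
$\Delta\le\frac14$ afterwards. Consequently
$$
\sum_k|W_k^{\lambda_k}(x)|\le M_1a(x)\Big(1+\sum_{r\ge0}2^{-r/2}\Big)
\le5M_1a(x),
$$
and the velocities remain in $\cK$.

The same estimate shows that $Z_k$ converges locally uniformly in $D$. Since
$a_k\to0$, the limit has the form $K(\tilde u)$ with $\tilde u$ continuous,
and (i) holds. Property (ii) follows by dominated convergence. Given $n$,
choose each $\lambda_k$ so large that the velocity potential of
$W_k^{\lambda_k}$, and the integrals of $W_k^{\lambda_k}$ against the first
$n$ members of a fixed dense sequence in $L^1$, are at most $2^{-k}/n$ in
size. Let $\varphi_n$ be the sum of these potentials. This gives (iii).
\end{proof}

Since $C_i>0$, the state $Z(x)$ is never of the form $K(u)$. By (iii), the
sequence $u_n$ therefore contains infinitely many distinct fields.

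\section{Breakdown of the Compensated Compactness Framework}

We can now prove the main result.

\begin{theorem}\label{hp}
Let $\gamma\ge1$, let $u_*$ be a supersonic state, and let $\delta>0$. There is
$\delta'>0$ with the following property. For every open set
$\Omega\subset\R^3$ and every $\bar\phi\in C^\infty(\Omega)$ with
$|\nabla\bar\phi-u_*|\le\delta'$, there are $\phi_n\in C^1(\Omega)$ such that
$u_n=\nabla\phi_n$ satisfies:
\begin{enumerate}
\item[(i)] $u_n$ is supersonic and $|u_n-u_*|\le\delta$;
\item[(ii)] $u_n$ solves \eqref{pf} and \eqref{mom}, and $\Div Q(u_n)=0$ for
every entropy flux $Q$;
\item[(iii)] $\phi_n-\bar\phi$ vanishes on $\partial\Omega$ and tends to zero
uniformly, so that $u_n\to\nabla\bar\phi$ weakly-$*$;
\item[(iv)] no subsequence of $u_n$ converges pointwise on a set of positive
measure.
\end{enumerate}
\end{theorem}

\begin{proof}
After a rotation, $u_*\in\cH$. Let $\cK_0\subset\cH$ be a closed ball centered
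at $u_*$. Fix a constant $a\le a_*$ with $5M_1a\le\delta/2$. Let
$(u_*,J_*,S_*)$ be the state with $C_i=a^2$, $\tau=0$, and $\kappa=0$; its
value of $\Delta$ is zero. If $\delta'\le\delta/2$ is small, then
$Z=(\nabla\bar\phi,J_*,S_*)$ and $a$ form an admissible pair on $\Omega$. The
field $Z$ solves \eqref{lin}, because $J_*$ and $S_*$ are constant. Theorem
\ref{main} and Lemma \ref{entropies} give (i)--(iii). On a set where a
subsequence converged pointwise, we would have $Z=K(\nabla\bar\phi)$ almost
everywhere. This proves (iv).
\end{proof}

\begin{theorem}\label{sharp}
Let $\gamma\ge1$, $0<q^*<q_{cav}$, and let $\Omega\subset\R^3$ be open and
nonempty. Conditions {\rm(A.1)--(A.2)} imply precompactness in
$L^1_{loc}(\Omega)$ if and only if $q^*\le q_{cr}$. If $q^*>q_{cr}$, there is a
sequence of continuous exact solutions satisfying {\rm(A.1)--(A.2)} whose weak
limit does not solve \eqref{pf}.
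\end{theorem}

\begin{proof}
The case $q^*\le q_{cr}$ is due to \cite{HWW}; we recall the argument. By the
div-curl lemma, the Young measure $\nu$ of a subsequence satisfies
$$
\iint(m(u)-m(u'))\cdot(u-u')\,d\nu(u)\,d\nu(u')=0 .
$$
Since $g>0$ for $q<q_{cr}$, the integrand is positive for $u\ne u'$ in the
closed sonic ball. Hence $\nu$ is a Dirac mass.

If $q^*>q_{cr}$, take $u_*=q_*e_1$ with $q_{cr}<q_*<q^*$, and
$\delta=q^*-q_*$. We may assume $0\in\Omega$. Apply Theorem \ref{hp} to
$\bar\phi=u_*\cdot x+\delta'\cos x_2$. At the origin,
$\Div m(\nabla\bar\phi)=-\delta'\rho(q_*)\ne0$.
\end{proof}

\begin{remark}
The sequence in Theorem \ref{hp} takes its values in an arbitrarily small ball.
It therefore also satisfies the remaining hypotheses of the planar theorem in
\cite{Mor85,Mor95}: it avoids stagnation and cavitation, and its flow angles
are bounded.
\end{remark}

\section{Continuous Transonic Flows past Indented Obstacles}

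In this section we ask only for a continuous solution of \eqref{pf}. The
component $S$ is then at our disposal, and Theorem \ref{main} takes a simple
form.

\begin{lemma}\label{mass}
There are $\delta_1,M_2>0$, depending only on $\gamma$ and $\cK_0$, with the
following property. Let $u:D\to\cK_0$ and $\mu:D\to\R^3$ be smooth, with
$$
0<|\mu|\le\delta_1,\qquad\Big|\frac\mu{|\mu|}+\frac u{|u|}\Big|\le\delta_1 .
$$
Then there is a Lipschitz function $\varphi$, vanishing outside $D$ and of
class $C^1$ in $D$, such that $|\nabla\varphi|\le M_2|\mu|^{1/2}$ in $D$, and
$m(u+\nabla\varphi)-m(u)-\mu$, extended by zero, is divergence free in $\R^3$.
\end{lemma}

\begin{proof}
For $b\in\R^3$, let $Z(u,b)=(u,J,S)$ be the state with $C_i=\ell_i\cdot b$,
$\tau=0$, and $\kappa=0$. By Lemma \ref{onto}(i) and \eqref{cubic}, with
$\xi_i=E\ell_i$,
\begin{gather*}
J-m(u)=\sum_i(\ell_i\cdot b)\mu_i+O(|b|^2),\\
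\mu_i=\frac12D^3L(\xi_i,\xi_i,\cdot)
=-\frac{\rho\,u\cdot\xi_i}{c^2}
\Big(\xi_i+\frac{\gamma-1}{2c^2}(u\cdot\xi_i)u\Big).
\end{gather*}
In the frame $(u/q,n_1,n_2)$ we have $\mu_i=-\diag(k_0,k_1,k_1)\ell_i$ with
$k_0,k_1>0$. Thus the derivative of $b\mapsto J-m(u)$ at $b=0$ is a negative
diagonal matrix. By the inverse function theorem, the equation $J-m(u)=\mu$ has
a smooth solution $b$ with $b_0$ comparable to $|\mu|$ and
$|b_1|+|b_2|=O(\delta_1)b_0$. For small $\delta_1$, the pair
$(Z(u,b),\sqrt{b_0})$ is admissible, and Theorem \ref{main} applies.
\end{proof}

Let $\Omega\subset\R^3$ be a flow region with smooth boundary, and let $\bn$ be
the unit normal pointing into $\Omega$. Near $\partial\Omega$, write
$x=x'+z\bn(x')$ with $x'\in\partial\Omega$. For a small function $d\ge0$ on
$\partial\Omega$, let $\Omega_d\supset\Omega$ be the region bounded by
$z=-d(x')$. Thus the obstacle is indented to the depth $d$.

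\begin{theorem}\label{dent}
Let $\phi_0\in C^1(\overline\Omega)$ be the potential of a solution of
\eqref{pf} with $\nabla\phi_0\cdot\bn=0$ on $\partial\Omega$. Let
$\Sigma\subset\partial\Omega$ be a compact set near which $\phi_0$ is smooth up
to the boundary and on which $\nabla\phi_0\in\cH$. Then, for every smooth
$d\ge0$ supported in $\Sigma$ with $\|d\|_{C^3}$ sufficiently small, there is
$\phi\in C^1(\overline{\Omega_d})$ such that $\nabla\phi$ solves \eqref{pf} in
$\Omega_d$ and is tangent to $\partial\Omega_d$ at every point. Moreover,
$\phi=\phi_0$ in $\Omega_d\setminus D$, where $D$ is the layer
$$
D=\{0<z+d(x')<\sqrt{d(x')}\}.
$$
\end{theorem}

The condition on $\Sigma$ says that the flow there is supersonic and omits one
direction, for instance the direction opposite to the free stream.

\begin{proof}
Extend $\phi_0$ smoothly across $\partial\Omega$ near $\Sigma$, and let
$\cK_0\subset\cH$ be a compact neighborhood of $\nabla\phi_0(\Sigma)$. Put
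$$
\e^2=\|d\|_{C^3},\qquad h=\sqrt d,\qquad t=z+d(x').
$$
Constants in this proof are independent of $d$. Since $d\ge0$, we have
$|\nabla d|^2=O(\e^2d)$. Hence, where $d>0$,
$$
h\le\e,\qquad\nabla h=O(\e),\qquad\nabla^2h=O(\e^2/h).
$$

\noindent\emph{Step 1: The slip condition.}
Let $\beta(x')$ be the value of $-\nabla\phi_0\cdot\nabla t/|\nabla t|^2$ at
$t=0$. It is a smooth function of $(x',d,\nabla d)$ that vanishes when
$(d,\nabla d)=0$. Thus $\beta=O(\e h)$ and $\|\beta\|_{C^2}=O(\e^2)$. Take a
smooth function $\zeta$ with $\zeta(0)=0$, $\zeta'(0)=1$, and $\zeta=0$ on
$[\frac12,\infty)$. Set
$$
\phi_1=\phi_0+\beta h\,\zeta(t/h)
$$
where $d>0$, and $\phi_1=\phi_0$ elsewhere. In $D$ we have
$\nabla(\phi_1-\phi_0)=O(\e h)$ and $\nabla^2(\phi_1-\phi_0)=O(\e)$. Hence
$\phi_1\in C^1(\overline{\Omega_d})$, and $\nabla\phi_1\cdot\nabla t=0$ at
$t=0$. Put $m_k=m(\nabla\phi_k)$ for $k=0,1$. Since $\Div m_0=0$ for $z\ge0$,
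the function $\Div m_1$ is $O(\e)$ in $D$ and vanishes for $t\ge h/2$.

\medskip\noindent\emph{Step 2: The mass deficit.}
In the coordinates $(x',t)$, the volume element is $\omega\,dA\,dt$, where $dA$
is the area element of $\partial\Omega$ and $\omega=1+O(\e)$ in $D$. A vector
field $V$ with components $(V',V^t)$ satisfies
$\omega\Div V=\Div'(\omega V')+\partial_t(\omega V^t)$. For a fixed level $z_1$
above the layer, define
$$
r=\omega\Div m_1,\qquad
b(x')=\int_{-d}^{z_1}\omega m_1'\,dz-\int_0^{z_1}\omega m_0'\,dz .
$$
We integrate the two divergences in $z$ and use the two slip conditions. This
gives the first of the relations
\begin{equation}\label{bdiv}
\Div'b=\int_0^hr\,dt=O(\e h),\qquad b=h^2\big(m_0(x')+O(\e)\big),
\end{equation}
and the second follows from Step 1. Let $\Psi(s)=3s^2-2s^3$ and
$\psi(s)=\Psi'(s)=6s(1-s)$. Define $\mu$ in $D$ by
$$
\omega\mu'=-\frac1h\psi(t/h)\,b,\qquad
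\omega\mu^t=\Div'\big(\Psi(t/h)\,b\big)-\int_0^tr\,dt .
$$
Then $\Div(m_1+\mu)=0$ in $D$. Furthermore,
$$
\omega\mu^t=\Big(\Psi\Div'b-\int_0^tr\,dt\Big)
-\frac t{h^2}\,\psi\,b\cdot\nabla h .
$$
The bracket is $O(\e t)$ for $t\le h/2$, and it equals $(\Psi-1)\Div'b$ for
$t\ge h/2$. By \eqref{bdiv}, $\mu^t=O(\e h\psi)$ throughout $D$. Therefore
$$
\mu=-h\,\psi(t/h)\big(m_0(x')+O(\e)\big).
$$
In particular $\mu$ extends continuously by zero outside $D$, and $m_1+\mu$ is
divergence free in $\Omega_d$.

\medskip\noindent\emph{Step 3: Conclusion.}
For small $\e$, Lemma \ref{mass} applies to $u=\nabla\phi_1$ and $\mu$. Set
$\phi=\phi_1+\varphi$. Then $\nabla\phi$ solves \eqref{pf} in $\Omega_d$. Since
$|\nabla\varphi|\le M_2|\mu|^{1/2}$, the function $\varphi$ is $C^1$ on $\R^3$
and its gradient vanishes outside $D$. Hence $\phi$ inherits the regularity and
the slip condition of $\phi_1$.
\end{proof}

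\begin{remark}
Theorem \ref{dent} applies to the shock-free transonic flows past profiles
obtained by the hodograph method (see \cite{Bers}), regarded as flows past
cylinders. The subsonic region and the far field are unchanged. There is no
conflict with \cite{Mor56}, which concerns planar flows. The new flows contain
no shocks, so the requirement that the density increase across shocks is
vacuous for them. We do not claim that they satisfy \eqref{mom}, or that
$\Div T$ has a sign.
\end{remark}

\section{Global Entropy Solutions past Lipschitz Wedges}

We finally consider a problem with uniform incoming flow in which the entropy
inequalities do hold. The two faces of a wedge can be treated separately.
Choose coordinates in which the edge is the $x_3$-axis, the unperturbed face is
$\{x_2=0,\ x_1>0\}$, and the incoming supersonic velocity is
$u_-=q_-(\cos\vartheta,-\sin\vartheta,0)$ with $0<\vartheta<\pi/2$. For a
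Lipschitz function $\psi(x_1,x_3)$ with $\psi(0,\cdot)=0$, the flow region is
$$
\Omega_\psi=\{x_1\le0,\ x_2>-x_1\tan\vartheta\}\cup
\{x_1>0,\ x_2>\psi(x_1,x_3)\}.
$$
We assume that the straight wedge carries a shock with a supersonic state
$u_+=q_+e_1$ behind it:
\begin{equation}\label{RH}
q_{cr}<q_+<q_-\cos\vartheta,\qquad
\big(m(u_+)-m(u_-)\big)\cdot(u_+-u_-)=0 .
\end{equation}
With $j(q)=\rho q$, the last expression equals
$$
\big(j(q_+)-j(q_-)\cos\vartheta\big)(q_+-q_-\cos\vartheta)
+j(q_-)q_-\sin^2\vartheta .
$$
Since $j$ decreases on the supersonic range, \eqref{RH} has a solution for all
small $\vartheta$.

\begin{theorem}\label{wedge}
Assume \eqref{RH}, and let $\delta>0$. If the Lipschitz constant of $\psi$ is
sufficiently small, there are infinitely many solutions $u$ of \eqref{pf} in
$\Omega_\psi$ with the following properties:
\begin{enumerate}
\item[(i)] $u=u_-$ ahead of a half-plane $\mathcal S$ attached to the edge.
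Behind $\mathcal S$, the field $u$ is continuous and $|u-u_+|\le\delta$.
\item[(ii)] The slip condition holds in the sense of normal traces:
$\int_{\Omega_\psi}\rho u\cdot\nabla\zeta\,dx=0$ for all
$\zeta\in C_c^\infty(\R^3)$.
\item[(iii)] In $\Omega_\psi$, $\Div T(u)$ is a measure supported on
$\mathcal S$, and the entropy inequalities \eqref{ineq} hold.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cK_0\subset\cH$ be a closed ball centered at $u_+$. By Lemma
\ref{onto}(i), the state with velocity $qe_1$ and with $C_i=a^2$, $\tau=0$,
$\kappa=0$ equals
$$
K(qe_1)+\frac{a^2}2\sum_iD^2K(E\ell_i,E\ell_i)+O(a^4).
$$
The first two terms are invariant under rotations about $e_1$. Averaging over
these rotations therefore changes the state by $O(a^4)$. It does not change
$\sigma$, because $F_R^{qe_1}$ is invariant. We obtain states
$$
Z(q,a)=\big(qe_1,\ j(q,a)e_1,\ S(q,a)\big),\qquad\Delta(Z(q,a),a)=O(a),
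$$
which are smooth in $(q,a)$ and reduce to $K(qe_1)$ at $a=0$. Consider the jump
condition
\begin{equation}\label{RHa}
\big(j(q,a)e_1-m(u_-)\big)\cdot(qe_1-u_-)=0 .
\end{equation}
The derivative of its left side in $q$ at $(q_+,0)$ is
$$
j'(q_+)(q_+-q_-\cos\vartheta)+j(q_+)-j(q_-)\cos\vartheta>0 .
$$
Hence \eqref{RHa} has a solution $q=q(a)$ that tends to $q_+$ as $a\to0$. Let
$\bn$ be the unit vector in the direction $u_--qe_1$, and set
$$
\mathcal S=\{x\cdot\bn=0,\ x_1>0\},\qquad f=\big(S(q,a)-T(u_-)\big)\bn .
$$
By Lemma \ref{shock} and continuity, we can fix $a\le a_*$ so small that
$X\cdot f>0$ for all $X\in\mathcal M(u_-)$. We also require $qe_1\in\cK_0$,
$\Delta\le\frac14$, and $|q-q_+|+5M_1a\le\delta$.

Let $\e$ be the Lipschitz constant of $\psi$, and let $D$ be the open region
between $\mathcal S$ and the perturbed face. The function on $\partial D$ that
equals $\psi$ on the face and zero on $\mathcal S$ has Lipschitz constant
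$O(\e)$, since $|\psi|\le\e x_1$. Its Whitney extension $\tilde\psi$ is smooth
in $D$ and has Lipschitz constant $O(\e)$; see
\cite[Chapter VI, Section 2]{Stein}. Define
$$
Z=\big(qe_1,\ j(q,a)\nabla(x_2-\tilde\psi)\times e_3,\ S(q,a)\big)
\quad\text{in }D,\qquad Z=K(u_-)\quad\text{in }\Omega_\psi\setminus D .
$$
For small $\e$, the pair $(Z,a)$ is admissible on $D$.

The velocity of $Z$ is continuous in the tangential directions across
$\mathcal S$, so it is curl free. The mass flux of $Z$ is
$\nabla\Psi\times e_3$, where
$$
\Psi=j(q,a)(x_2-\tilde\psi)\quad\text{in }D,\qquad
\Psi=j(q_-)(x_2\cos\vartheta+x_1\sin\vartheta)\quad
\text{in }\Omega_\psi\setminus D .
$$
By \eqref{RHa}, $\Psi$ is continuous across $\mathcal S$, and it vanishes on
$\partial\Omega_\psi$. The mass flux, extended by zero, is therefore divergence
free in $\R^3$. The divergence of the last component of $Z$ in $\Omega_\psi$ is
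$f$ times the area measure on $\mathcal S$. By Theorem \ref{main}(ii), all
three properties pass to the infinitely many fields obtained by applying that
theorem in $D$. Together with Theorem \ref{main}(i), this proves (i)--(iii).
\end{proof}

\begin{remark}
For small $\delta$, Lemma \ref{shock} shows that the density increases across
$\mathcal S$ and that the normal velocity passes from supersonic to subsonic.
Thus the classical admissibility conditions hold as well. Global solutions for
planar wedges whose slope has small total variation were constructed in
\cite{Zhang,CZZ}, and local solutions for smooth three-dimensional wings in
\cite{SChen}. Theorem \ref{wedge} requires no smoothness, decay, or bounded
variation of the slope, but its solutions are less regular than those and are
not unique. In particular, for $\psi=0$ the entropy conditions do not single
out the classical oblique shock among three-dimensional flows.
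\end{remark}

\end{document}
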